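# A short construction of self-similar tilings for every complex Perron number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof that every complex Perron number λ is the expansion of a self-similar tiling of the plane. The tiling is read off from the fixed point of an explicit operator on Lipschitz functions. The proof uses no triangulations or boundary curves, and it gives the expansion λ itself rather than a power. The same construction gives tilings with rotational symmetry, and it proves the conjecture of Kenyon and Solomyak on diagonalizable expansions in all dimensions.

## 1. Introduction

A *tile* in a Euclidean space $E$ is a nonempty compact set that is the closure of its interior. A *tiling* is a cover of $E$ by tiles with disjoint interiors. We write $B(x,r)$ for the closed ball. A set is *relatively dense* if it meets every ball of some fixed radius.

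Let $\varphi$ be an expanding linear map of $E$. A tiling is *self-affine with expansion $\varphi$* if its tiles carry an equivalence relation $\sim$ with the following properties.

- **(T1)** There are finitely many equivalence classes, and equivalent tiles are translates.
- **(T2)** For each tile $T$, the set $\varphi T$ is a union of tiles.
- **(T3)** If $T\sim T+v$, then for each tile $T'\subset\varphi T$ the set $T'+\varphi v$ is a tile equivalent to $T'$.
- **(T4)** (Quasiperiodicity.) For each $r$ there is an $r'$ such that, for all $x,y$, some translation carries all tiles meeting $B(x,r)$ to equivalent tiles inside $B(y,r')$.

When $E=\mathbb C$ and $\varphi z=\lambda z$, the tiling is *self-similar with expansion $\lambda$*. A *complex Perron number* is an algebraic integer $\lambda$, real or not, with $|\lambda|>1$, whose Galois conjugates other than $\lambda$ and $\bar\lambda$ have modulus less than $|\lambda|$.

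**Theorem 1.** *Every complex Perron number is the expansion of a self-similar tiling of the plane.*

### Previous work

The one-dimensional analogue follows from work of Lind [Li]. Thurston [Th] showed that the expansion of a planar self-similar tiling must be a complex Perron number, and he stated the converse without proof.

Theorem 1 is the main theorem of Kenyon [Ke]. His argument subdivides inflated lattice triangles using Delaunay triangulations. It records each triangle's neighbours, matches triangles at different stages of inflation, and inserts a central tile. It then redraws all edges by a limiting process.

Kenyon and Solomyak [KS, §1] later reported that the proof in §4.5 of [Ke] is incomplete. They note that a version of it gives the expansion $\lambda^k$ for large $k$. They also note that the free-group construction of [Ke, §6] is unaffected, but does not cover all complex Perron numbers. I know of no later complete proof.

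The paper [KS] also proves a necessary condition on diagonalizable expansions in any dimension and conjectures that it is sufficient. Kwapisz [Kw] extended the necessity theorem to non-diagonalizable maps.

### What is new

We prove Theorem 1 in full by iterating three operations on a Lipschitz graph in a space containing a lattice.

1. **Inflate** the graph. By the Perron condition, this lowers its slope.
2. **Round** it using a very fine lattice. This leaves finitely many local shapes.
3. **Pin** it flat at each lattice point that it nearly touches. This erases the graph's past near that point.

Rounding and pinning together add no more slope than inflation removes. Since their cost can be made arbitrarily small, one inflation per step suffices, so there are no stages to match. Pinning gives both a fixed graph and its quasiperiodicity. The tiles are then obtained from the level sets of a single function.

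Apart from calculus and basic facts about number fields, we use only Kronecker's theorem, in this form: *if a subgroup of $\mathbb R^d$ is not dense, some nonzero linear form takes integer values on it.*

Section 6 deduces the existence half of Kenyon's theorem on rotational symmetry, and the Kenyon–Solomyak conjecture for diagonalizable maps. As in the definitions and theorems of [Ke] and [KS], tiles need not be connected. The construction in [Ke] aims at topological discs, and we make no such claim for ours.

Several ideas are borrowed. Lifting to a lattice is due to Thurston. Kenyon uses lattice points near a flattened surface, and his recurring central tile is the ancestor of our pins. Inflation is Hadamard's graph transform. Section 5 combines the set equations of [LW, So] with Bowen's method of cutting an overlapping cover into a Markov partition [Bo].

## 2. The lattice

Let $E\ne0$ and $F$ be Euclidean spaces, with $F=0$ allowed. Let $\varphi:E\to E$ and $\psi:F\to F$ be linear. Let $L$ be a subgroup of $E$, and let $z\mapsto z^*$ be a homomorphism $L\to F$. Assume:

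- **(H1)** $\Gamma=\{(z,z^*):z\in L\}$ is a lattice in $E\times F$, and $L^*=\{z^*:z\in L\}$ is dense in $F$.
- **(H2)** $\varphi L\subset L$ and $(\varphi z)^*=\psi z^*$.
- **(H3)** For some $\rho>1>\theta>0$, we have $|\varphi x|\ge\rho|x|$ on $E$ and $|\psi y|\le\theta\rho|y|$ on $F$.

**Theorem 2.** *Under (H1)–(H3), there is a self-affine tiling of $E$ with expansion $\varphi$.*

**Data from a number field.** Let $K$ be a number field with ring of integers $\mathcal O$, and let $\lambda\in\mathcal O$. The embeddings $\sigma$ of $K$, taken up to complex conjugation, identify $\mathcal O$ with a lattice in a product of copies of $\mathbb R$ and $\mathbb C$. Multiplication by $\lambda$ acts on the factor $\sigma$ as multiplication by $\sigma(\lambda)$.

Suppose $1<\rho\le\max_\sigma|\sigma(\lambda)|$. Let $E$ be the product of the factors with $|\sigma(\lambda)|\ge\rho$, and let $F$ be the product of the others. Let $\varphi$ and $\psi$ be the actions of $\lambda$. The projection of $\mathcal O$ to $E$ is injective. Call its image $L$, and let $z^*$ be the $F$-coordinate of the point above $z$.

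Only the density in (H1) needs proof. If it failed, Kronecker's theorem would give a nonzero linear form on $E\times F$ that vanishes on $E$ and is integral on $\mathcal O$. Since the trace pairing is nondegenerate, this form is the linear extension of $x\mapsto\operatorname{Tr}(\xi x)$ for some nonzero $\xi\in K$. No conjugate of $\xi$ is zero, so the form is nonzero on every factor, a contradiction.

**Theorem 2 implies Theorem 1.** Take $K=\mathbb Q(\lambda)$ and $\rho=|\lambda|$. The Perron condition says that $E$ has just one factor, given by the inclusion $K\subset\mathbb C$. If $\lambda$ is not real, then $E=\mathbb C$ and $\varphi z=\lambda z$. If $\lambda$ is real, then $E=\mathbb R$, and we use the product of two copies of the data. ∎

Sections 3–5 prove Theorem 2.

## 3. Inflating, rounding and pinning

Choose constants in the following order.

1. Take $\varepsilon>0$ with $\theta+3\varepsilon\le1$ and $\kappa:=(1-\varepsilon)(\rho-\varepsilon)>1$. In particular $\varepsilon<1/3$.

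2. Take $s>0$ with $|v|+|v^*|\ge4s$ for all nonzero $v\in L$. Put $a=\varepsilon s$ and $\eta=ae^{-1/\varepsilon}$.

3. Take $r_0$ such that for every $(x,y)\in E\times F$ there is a $z\in L$ with
$$|z-x|<r_0,\qquad |z^*-y|<\eta/3.\tag{1}$$
This is possible because the points $(x,y)$ admitting such a $z$ form an open $\Gamma$-invariant set. By (H1), these sets exhaust the compact torus $(E\times F)/\Gamma$ as $r_0\to\infty$.

4. Take an integer $n\ge1$, and then $\delta>0$, with
$$\theta^nr_0\le\eta/3,\qquad \delta\,(1+\|\psi\|+\dots+\|\psi\|^{n-1})\le\varepsilon\eta.\tag{2}$$

Let $\mathcal H$ be the set of 1-Lipschitz maps $E\to F$, and let $\mathcal H_0=\{f\in\mathcal H:f(0)=0\}$. The group $L$ acts on maps by translating their graphs:
$$f_v(x)=f(x+v)-v^*.$$

### Inflating

Put $If=\psi\circ f\circ\varphi^{-1}$. By (H2) and (H3),
$$I(f_v)=(If)_{\varphi v},\qquad \operatorname{Lip}(If)\le\theta\operatorname{Lip}(f).$$

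### Rounding

Fix a smooth radial probability density $\chi$ on $E$ supported in $B(0,\delta/2)$. Take $c>0$ with $6c\le\delta$ and $3c\int|\nabla\chi|\le\varepsilon$. Take an integer $m$ so large that every point of $E\times F$ is within $c$ of $\frac1m\Gamma$. For $f\in\mathcal H$ let
$$X(f)=\{(p,q)\in\tfrac1m\Gamma:\ |q-f(p)|\le2c\}.$$
Let $\bar f(x)$ be the mean of $q$ over the points $(p,q)\in X(f)$ with $|p-x|\le c$. There are finitely many such points. There is at least one, namely any point of $\frac1m\Gamma$ within $c$ of $(x,f(x))$. The function $\bar f$ is measurable, and $|\bar f-f|\le3c$. Define the convolution
$$Qf=\bar f*\chi .$$

**Lemma 3.** *The operator $Q$ has the following properties on $\mathcal H$.*

*(a) $|Qf-f|\le\delta$ and $\operatorname{Lip}(Qf)\le\operatorname{Lip}(f)+\varepsilon$.*

*(b) $Q(f_v)=(Qf)_v$ for $v\in L$, and $Qf(x)$ depends only on $f|_{B(x,\delta)}$.*

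*(c) For each $r$, there are only finitely many restrictions $Qf|_{B(0,r)}$ with $f\in\mathcal H_0$.*

*Proof.* Write $Qf=f*\chi+(\bar f-f)*\chi$. The first term is within $\delta/2$ of $f$ and has Lipschitz constant at most $\operatorname{Lip}(f)$. The second has norm at most $3c\le\delta/2$, and its derivative has norm at most $3c\int|\nabla\chi|\le\varepsilon$. This proves (a).

We have $X(f_v)=X(f)-(v,v^*)$, and $Qf(x)$ is determined by the part of $X(f)$ over $B(x,\delta)$. This proves (b).

If $f\in\mathcal H_0$, the part of $X(f)$ over $B(0,r+\delta)$ lies in a bounded subset of $\frac1m\Gamma$ independent of $f$. That subset is finite, which proves (c). ∎

### Pinning

A *pin* of $f\in\mathcal H$ is a point $z\in L$ with $|z^*-f(z)|\le\eta$. Distinct pins $z,w$ satisfy
$$4s\le|z-w|+|z^*-w^*|\le2|z-w|+2\eta,$$
so $|z-w|\ge s$. In particular, the balls of radius $a$ around the pins are disjoint.

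Let $\beta$ be the continuous cutoff
$$\beta(x)=\begin{cases}1,&|x|\le\eta,\\ \varepsilon\log(a/|x|),&\eta\le|x|\le a,\\ 0,&|x|\ge a,\end{cases}$$
and define
$$Pf(x)=f(x)+\sum_{z\text{ a pin of }f}\beta(x-z)\,\bigl(z^*-f(x)\bigr).$$
Then $Pf=z^*$ on $B(z,\eta)$ for each pin $z$, and $Pf=f$ at distance more than $a$ from the pins. Also $P(f_v)=(Pf)_v$, and $Pf(x)$ depends only on $f|_{B(x,a)}$.

On the annulus $\eta<|x-z|<a$ around a pin,
$$|z^*-f(x)|\le2|x-z|,\qquad |\nabla\beta(x-z)|=\varepsilon/|x-z|.$$
Since $0\le\beta\le1$, the product rule, applied almost everywhere, gives
$$\operatorname{Lip}(Pf)\le\operatorname{Lip}(f)+2\varepsilon.$$

### The composite

Since $\theta+3\varepsilon\le1$, the operator
$$S=P\circ Q\circ I$$
is well defined and maps $\mathcal H$ to itself. It inherits three properties from its factors.

- **(S1)** $S(f_v)=(Sf)_{\varphi v}$ for $v\in L$.
- **(S2)** If $f=g$ on $B(x,r)$, then $Sf=Sg$ on $B(\varphi x,\rho r-\delta-a)$.
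- **(S3)** For each $r$, there are only finitely many restrictions $Sf|_{B(0,r)}$ with $f\in\mathcal H_0$.

## 4. The fixed graph

**Lemma 4.** *There is an $h\in\mathcal H_0$ with $Sh=h$ such that, for all $f\in\mathcal H_0$ and $k\ge0$,*
$$S^{k+1}f=h\quad\text{on }B(0,\kappa^k\eta).$$

*Proof.* If $f\in\mathcal H_0$, then $|QIf(0)|\le\delta\le\eta$. So $0$ is a pin of $QIf$, and $Sf=0$ on $B(0,\eta)$. In particular $S\mathcal H_0\subset\mathcal H_0$.

We claim that for $f,g\in\mathcal H_0$ and $t\ge\eta$,
$$f=g\text{ on }B(0,t)\quad\Longrightarrow\quad Sf=Sg\text{ on }B(0,\kappa t).\tag{3}$$
Since $\delta\le\varepsilon t$, the maps $QIf$ and $QIg$ agree on $B(0,(\rho-\varepsilon)t)$. Both have $0$ as a pin.

Let $|x|\le\kappa t$, and let $z\ne0$ be a pin of either map with $|z-x|\le a$. Then $|z|\ge s$, so $|z-x|\le\varepsilon|z|$. Hence
$$|z|\le|x|/(1-\varepsilon)\le(\rho-\varepsilon)t,$$
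and $z$ is a pin of both maps. The two maps thus have the same value at $x$ and the same pins within $a$ of $x$. This proves (3).

By induction, the restriction of $S^{k+1}f$ to $B(0,\kappa^k\eta)$ is independent of $f\in\mathcal H_0$. These restrictions are compatible as $k$ varies, because $S^{k+2}f=S^{k+1}(Sf)$. They define a map $h\in\mathcal H_0$. Applying (3) to $h$ and $S^{k+1}f$ gives $Sh=h$ on $B(0,\kappa^{k+1}\eta)$ for every $k$. ∎

Consider the lattice points on the graph of $h$:
$$\Lambda=\{z\in L:h(z)=z^*\}=\{z\in L:h_z\in\mathcal H_0\}.$$
These points are pins of $h$, so they are at least $s$ apart. By (S1),
$$h_{\varphi v}=S(h_v)\qquad(v\in L),\tag{4}$$
and therefore $\varphi\Lambda\subset\Lambda$.

The next lemma is the key step. A part of the graph that escapes pinning for $n$ steps is so nearly horizontal that it must pass close to a lattice point.

**Lemma 5.** *The set $\Lambda$ is relatively dense.*

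*Proof.* Since $h=P(QIh)$, every pin of $QIh$ lies in $\Lambda$. Hence
$$\operatorname{dist}(u,\Lambda)>a\quad\Longrightarrow\quad h(u)=QIh(u)\ \text{ and }\ |h(u)-Ih(u)|\le\delta.\tag{5}$$

Let $x\in E$, and choose $z\in L$ as in (1) with $y=I^nh(x)$. The map $I^nh$ is $\theta^n$-Lipschitz, so (2) gives
$$|z^*-I^nh(z)|\le2\eta/3.$$

Suppose that all the points $\varphi^{-j}z$ with $0\le j<n$ are at distance more than $a$ from $\Lambda$. By (5) and (2),
$$|h(z)-I^nh(z)|=\Bigl|\sum_{j=0}^{n-1}\psi^j\,(h-Ih)(\varphi^{-j}z)\Bigr|\le\varepsilon\eta\le\eta/3.$$
Thus $|z^*-QIh(z)|=|z^*-h(z)|\le\eta$. So $z$ is a pin of $QIh$ and lies in $\Lambda$, contradicting the supposition for $j=0$.

Some $\varphi^{-j}z$ with $0\le j<n$ is therefore within $a$ of $\Lambda$. Since $\varphi^j\Lambda\subset\Lambda$, we get $\operatorname{dist}(x,\Lambda)\le r_0+\|\varphi\|^na$. ∎

It follows that each set $\varphi^k\Lambda$ is relatively dense.

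Call $v\in L$ a *period on* a set $U\subset E$ if $h_v=h$ on $U$. In that case $-v$ is a period on $U+v$, and $(\Lambda\cap U)+v\subset\Lambda$. If also $w$ is a period on $U+v$, then $v+w$ is a period on $U$.

**Lemma 6.** *For each $r$ there is an $r'$ such that, for all $x,y\in E$, some period $v$ on $B(x,r)$ satisfies $|x+v-y|\le r'$.*

*Proof.* Since $\varphi\Lambda$ is relatively dense, we may enlarge $r$ and assume $x\in\varphi\Lambda$. By (4) and (S3), only finitely many restrictions $h_x|_{B(0,r)}$ occur for such $x$. Choose a representative point of $\varphi\Lambda$ for each restriction, and let $B(0,t)$ contain all the representatives. If $x'$ represents $x$, then $x'-x$ is a period on $B(x,r)$.

Choose $k$ with $\kappa^k\eta\ge t+r$. By (4) and Lemma 4, every $w\in\varphi^{k+1}\Lambda$ is a period on $B(0,t+r)$, which contains $B(x',r)$. So $v=x'-x+w$ is a period on $B(x,r)$, and $|x+v-y|\le t+|w-y|$. Taking $w$ nearest to $y$ bounds this independently of $x$ and $y$. ∎

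## 5. The tiles

Choose $C\ge\delta+a$ such that every point of $E$ is within $C$ of $\varphi\Lambda$, and put $R=C/(\rho-1)$. For $r\ge R$ we have $\rho r-\delta-a\ge r$. So (4) and (S2) give
$$v\text{ is a period on }B(x,r)\ \Longrightarrow\ \varphi v\text{ is a period on }B(\varphi x,r)\qquad(r\ge R).\tag{6}$$

### Step 1. An overlapping cover

For $z,w\in\Lambda$, write $z\to w$ if $|w-\varphi z|\le C$. Each point of $\Lambda$ has at least one predecessor and finitely many successors. Define
$$A_z=\Bigl\{\lim_{k\to\infty}\varphi^{-k}z_k:\ z=z_0\to z_1\to z_2\to\cdots\Bigr\}.$$
The terms with indices $k$ and $k+1$ differ by at most $C\rho^{-k-1}$. So the limits exist, and $A_z\subset B(z,R)$. The set $A_z$ is compact, being a continuous image of the compact space of paths from $z$. The path $z_k=\varphi^kz$ shows that $z\in A_z$. Splitting paths by their first step gives
$$\varphi A_z=\bigcup_{z\to w}A_w.\tag{7}$$

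The union $A$ of the sets $A_z$ is closed, since the family is locally finite. Every point of $\Lambda$ has a predecessor, so (7) gives $\varphi A=A$. Thus $A$ contains the dense set $\bigcup_k\varphi^{-k}\Lambda$, and $A=E$.

### Step 2. Cutting the cover into tiles

Put
$$J(x)=\{z\in\Lambda:x\in A_z\},$$
and call the level sets of $J$ *cells*. Since $\emptyset\ne J(x)\subset\Lambda\cap B(x,R)$, each cell has diameter at most $2R$, and only finitely many cells meet any bounded set.

**The tiles are the closures of the nonempty interiors of cells.**

Each tile is compact and is the closure of its interior. Distinct tiles have disjoint interiors, because they are closures of disjoint open sets. The function $J$ is locally constant off the closed nowhere dense set $\bigcup_z\partial A_z$, so the union of the tiles is dense. By local finiteness that union is closed. Hence the tiles form a tiling.

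By (7),
$$J(x)=\{z\in\Lambda: z\to w\text{ for some }w\in J(\varphi x)\}.$$
So $\varphi^{-1}$ maps each cell into a cell, and hence each tile into a tile. A tile that meets the interior of $\varphi T$ therefore lies in $\varphi T$. These tiles are finite in number and cover the interior of $\varphi T$, so their union is $\varphi T$. This is **(T2)**.

### Step 3. Periods carry tiles to tiles

We first show that
$$v\text{ is a period on }B(x,R)\quad\Longrightarrow\quad J(x+v)=J(x)+v.\tag{8}$$
Let $z\in J(x)$, and let $(z_k)$ be a path from $z$ with $\varphi^{-k}z_k\to x$. Then $\varphi^kx\in A_{z_k}$, so $z_k\in B(\varphi^kx,R)$. By (6), $\varphi^kv$ is a period on that ball, so $z_k+\varphi^kv\in\Lambda$. These points form a path showing that $z+v\in J(x+v)$. The reverse inclusion follows by using $-v$ at $x+v$.

For a tile $T$, let $N(T)=\bigcup_{x\in T}B(x,3R)$. We claim that
$$v\text{ is a period on }N(T)\quad\Longrightarrow\quad T+v\text{ is a tile}.\tag{9}$$
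Take $x$ in the interior of the cell defining $T$. By (8), $J(u+v)=J(u)+v$ for all $u\in B(x,2R)$. The cells of $x$ and $x+v$ lie in $B(x,2R)$ and $B(x+v,2R)$ respectively. So the second cell is the first translated by $v$, which proves (9).

### Step 4. Tile types

Declare $T\sim T+v$ whenever $v$ is a period on $N(T)$. By the rules for inverting and composing periods, this is an equivalence relation.

Suppose $T\sim T+v$, and let $T'\subset\varphi T$ be a tile. By (6) with $r=3R$, the vector $\varphi v$ is a period on $N(T')$. By (9), $T'+\varphi v$ is a tile, and it is equivalent to $T'$. This is **(T3)**.

If a tile $T$ meets $B(x,r)$, then $N(T)\subset B(x,r+5R)$. Apply Lemma 6 with radius $r+5R$. By (9), the resulting period carries all tiles meeting $B(x,r)$ to equivalent tiles inside a ball about $y$ whose radius depends only on $r$. This is **(T4)**.

Finally, take $y=0$ in (T4). A fixed ball contains only finitely many tiles, so there are finitely many equivalence classes. This is **(T1)**. The same argument shows that there are finitely many patches of any given radius, up to translations that preserve types.

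This proves Theorem 2, and with it Theorem 1. ∎

## 6. Two further consequences

The first is the existence half of [Ke, Theorem 3].

**Corollary 7.** *Let $\zeta$ be a root of unity and let $\lambda\in\mathbb C$. Suppose that $\mu=\lambda$ or $\mu=\lambda\zeta$ is a complex Perron number with $\zeta\in\mathbb Q(\mu)$. Then there is a self-similar tiling with expansion $\lambda$ that is invariant under multiplication by $\zeta$.*

*Proof.* Let $K=\mathbb Q(\mu)$. Both $\lambda$ and $\zeta$ are integers of $K$. For every embedding $\sigma$ we have $|\sigma(\zeta)|=1$, and hence $|\sigma(\lambda)|=|\sigma(\mu)|$. So Section 2, with $\rho=|\lambda|$ and with two copies if $K$ is real, gives data with $E=\mathbb C$ and $\varphi z=\lambda z$.

Multiplication by $\zeta$ acts isometrically on $E$ and $F$, preserves $\Gamma$, and commutes with $\varphi$ and $\psi$. Since $\chi$ and $\beta$ are radial, the map $f\mapsto\zeta\circ f\circ\zeta^{-1}$ commutes with $I$, $Q$ and $P$. It therefore fixes $h$, which by Lemma 4 is the only fixed point of $S$ in $\mathcal H_0$. Hence $\zeta\Lambda=\Lambda$ and $\zeta A_z=A_{\zeta z}$, so $\zeta$ permutes the tiles. ∎

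The second is the characterization conjectured in [KS] for diagonalizable maps. The "only if" direction is the main theorem of that paper, and the "if" direction is what we add.

**Corollary 8.** *Let $\varphi$ be an expanding linear map of $\mathbb R^d$ that is diagonalizable over $\mathbb C$. Then $\varphi$ is the expansion of a self-affine tiling if and only if both of the following hold:*

1. *Every eigenvalue of $\varphi$ is an algebraic integer.*
2. *If $\lambda$ is an eigenvalue of multiplicity $k$, then every Galois conjugate $\lambda'$ of $\lambda$ with $|\lambda'|\ge|\lambda|$ is an eigenvalue of multiplicity at least $k$.*

*Proof of sufficiency.* For each minimal polynomial $q$ of an eigenvalue and each $j\ge1$, let $\Sigma_{q,j}$ be the set of roots of $q$ that are eigenvalues of multiplicity at least $j$. Together these sets list the eigenvalues of $\varphi$ with multiplicity.

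By condition 2, a nonempty $\Sigma_{q,j}$ consists of all roots of $q$ of modulus at least some $\rho>1$. Apply Section 2 with this $\rho$, a root $\lambda$ of $q$, and $K=\mathbb Q(\lambda)$. Theorem 2 gives a self-affine tiling whose expansion $\varphi_{q,j}$ has exactly the eigenvalues $\Sigma_{q,j}$, each simple.

The product of these tilings satisfies (T1)–(T4) factor by factor, with expansion $\bigoplus\varphi_{q,j}$. This map and $\varphi$ are real, are diagonalizable over $\mathbb C$, and have the same eigenvalues with multiplicity. They are therefore conjugate over $\mathbb R$, and the conjugacy carries the product tiling to the required one. ∎
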